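\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Aut}{\mathrm{Aut}}
\numberwithin{equation}{section}
\title[Bounded cohomology of cubulated groups and building lattices]{Infinite-dimensional bounded cohomology for cubulated groups and for lattices in two-dimensional buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a group acting properly and cocompactly on a CAT(0) cube complex is either virtually abelian or has infinite-dimensional real bounded cohomology in some degree. We also show that every cocompact lattice of a thick irreducible two-dimensional Euclidean building, exotic or not, has infinite-dimensional bounded cohomology in degree four. The same alternative follows for CAT(0) $2$-complexes without boundary. In particular, neither the Burger--Mozes simple groups nor the exotic $\widetilde A_2$-groups are boundedly acyclic. The cocycles are explicit, and are built from halfspaces or from the Steinberg module of the building at infinity. We detect them by averaging over random boxes in flats, which requires no knowledge of the subgroups or representations of the lattice.
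\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two disjoint halfspaces $\h^-,\h^+$ of a tree determine a function on pairs of vertices,
\begin{equation}\label{eq:eta}
\eta(x,x')=\one_{\h^-}(x)\one_{\h^+}(x')-\one_{\h^+}(x)\one_{\h^-}(x').
\end{equation}
Its coboundary vanishes on a triple unless the centre of the triple lies between the two halfspaces. So, on the Cayley tree of a free group, the sum of the translates of $\delta\eta$ is bounded. These are the cocycles of Brooks \cite{Bro}, and they span an infinite-dimensional subspace of the second bounded cohomology. For a cocompact lattice $\Gamma$ in a product of $k$ trees, one can equally write down the bounded $2k$-cocycle
\begin{equation}\label{eq:sum}
\sum_{\gamma\in\Gamma}\gamma\cdot(\delta\eta_1\smile\dots\smile\delta\eta_k).
\end{equation}
When $\Gamma$ is a product of free groups, this is a cross product of Brooks cocycles. When $\Gamma$ is irreducible, as for the simple groups of Burger and Mozes \cite{BMoz}, the sum does not factor, and there is no evident cycle on which to evaluate it.

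Such lattices are test cases for a general problem: can a group which acts geometrically (that is, properly and cocompactly) on a CAT(0) space have $H^n_b(\Gamma,\R)=0$ for all $n>0$ without being virtually abelian? Quasimorphisms rule this out when there is a rank one isometry, but they are often absent in higher rank. In this article we settle the problem for cube complexes and for $2$-complexes without boundary.

\subsection{Relation to existing work}

Bestvina and Fujiwara \cite{BF} showed that $H_b^2$ is infinite-dimensional for a non-elementary group acting properly on a proper CAT(0) space with a rank one isometry. Closest to our first theorem is a result of Caprace and Sageev \cite[Theorem H]{CS}: for a cocompact lattice of a geodesically complete cube complex, the space of quasimorphisms can be finite-dimensional only if the complex is a product of trees and the projections have boundary $2$-transitive closures. Irreducible lattices of this kind have no second bounded cohomology \cite{BMon}. Indeed, Bucher and Monod \cite{BuM} showed that with $k$ factors their bounded cohomology vanishes in all positive degrees below $2k$. For lattices in semisimple algebraic groups, Monod \cite{Mon} showed that below twice the rank all bounded classes come from the ambient group. To our knowledge, no nonzero real bounded class of positive degree was known for the Burger--Mozes groups or for exotic $\widetilde A_2$-groups.

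The local cocycle $\delta\eta$ appears for trees in \cite{MS}. For cube complexes it is a coordinate of the median class of Chatterji, Fern\'os and Iozzi \cite{CFI}, and Lemma \ref{lem:median} is a version of their boundedness estimate. Cross products of degree two classes are treated in \cite{Loh}. Cup products of median classes often vanish \cite{BFL}; note that in \eqref{eq:sum} we multiply before summing. For buildings, we lift along the chain complex of the Tits building to obtain a cocycle valued in its Steinberg module. This is a standard device, versions of which appear in \cite{Kli}, \cite{Mon} and \cite[Appendix B]{Xu}. Our measure on flats is the prouniform measure of \cite{BCL}. For $k=1$, our averaging argument is related to the positivity of the variance in central limit theorems for quasimorphisms \cite{CF,BH}.

\subsection{Structure of the paper}

Section \ref{sec:prelim} gives a criterion for the independence of bounded classes. Section \ref{sec:cubes} applies it to cube complexes and Section \ref{sec:buildings} to buildings. Apart from the final corollary, these two sections can be read independently.

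\subsection{Summary of methods and results}

Write $\overline H{}^n_b$ for reduced bounded cohomology, the quotient of $H_b^n$ by the classes of seminorm zero.

\begin{thm}\label{thm:cubes}
Let $\Gamma$ act geometrically on a CAT(0) cube complex, and suppose that $\Gamma$ is not virtually abelian. Let $k\ge1$ be the number of non-Euclidean irreducible factors of the essential core. Then $\overline H{}_b^{2k}(\Gamma,\R)$ is infinite-dimensional.
\end{thm}

\begin{thm}\label{thm:buildings}
Let $\Gamma$ act geometrically on a locally finite, thick, irreducible Euclidean building of dimension two. Then $\overline H{}_b^{4}(\Gamma,\R)$ is infinite-dimensional.
\end{thm}

In both cases there is an invariant measure on a space of parametrized flats or quasiflats. We take a long box in a random flat, subdivide it at an interior point, and weight it by a function of the flat near that point. The weight is chosen to have mean zero whenever half of the flat is held fixed. This kills the faces which stop at the interior point. The faces which run past it can be slid along the flat, and they cancel by orthogonality. The result is a sequence of chains of bounded norm whose boundaries tend to zero, on which our cocycles can be computed.

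\subsubsection{Application to products of trees}

Together with the vanishing theorem of \cite{BuM} quoted above, Theorem \ref{thm:cubes} determines the first nonvanishing degree.

\begin{cor}
Let $\Gamma$ be an irreducible cocompact lattice in $G_1\times\dots\times G_k$, where each $G_i$ is a closed strongly transitive group of automorphisms of a thick locally finite tree. The least $n>0$ with $H^n_b(\Gamma,\R)\ne0$ is $2k$, and this space is infinite-dimensional.
\end{cor}

\subsubsection{Application to $2$-complexes}

A $2$-complex is \emph{without boundary} if it is the union of its faces and every edge lies in at least two faces.

\begin{cor}\label{cor:two}
Let $\Gamma$ act geometrically on a piecewise Euclidean CAT(0) $2$-complex without boundary. Then either $\Gamma$ is virtually abelian, or one of $H^2_b(\Gamma,\R)$ and $H^4_b(\Gamma,\R)$ is infinite-dimensional.
\end{cor}

\subsection{Future work}

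We do not settle the problem for arbitrary CAT(0) groups, since both of our alternatives pass through a rank rigidity theorem. The criterion of Section \ref{sec:prelim} uses no geometry, however, and it would be interesting to apply it without first classifying the space.

\section{Preliminaries}\label{sec:prelim}

\subsection{Bounded cochains and products}

Let a countable group $\Gamma$ act on a set $V$ with finite stabilizers. The complex of bounded invariant functions on $V^{n+1}$ computes $H^n_b(\Gamma,\R)$ with its seminorm. Dividing $\Gamma$ by an amenable normal subgroup changes neither \cite[Chapter 4]{Fri}.

A \emph{chain} on a set is a finite real combination of ordered tuples, and we give chains the $\ell^1$-norm. For chains $\kappa_1,\dots,\kappa_k$ on $\Z$, write $\kappa_1\times\dots\times\kappa_k$ for their shuffle product, a chain on $\Z^k$. It satisfies the Leibniz rule and commutes with translations. A product of tuples is a signed sum of tuples whose $i$th coordinates are entries of $\kappa_i$, and the number of terms depends only on the degrees. If $\omega_i$ is an alternating $2$-cochain pulled back from the $i$th coordinate and each $\kappa_i$ is a $2$-chain, then
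\begin{equation}\label{eq:ez}
(\omega_1\smile\dots\smile\omega_k)(\kappa_1\times\dots\times\kappa_k)=\prod_i\omega_i(\kappa_i).
\end{equation}
The same holds with the cup product taken in any order.

\subsection{Flows and test functions}

A \emph{box} in $\R^k$ is a product of closed intervals with integer or infinite endpoints. The $2k$ boxes $\{t_i\le0\}$ and $\{t_i\ge0\}$ are the \emph{coordinate halves}.

\begin{defn}
A \emph{flow of rank $k$} over $V$ consists of the following.
\begin{enumerate}
\item A locally compact second countable space $Y$ with a proper cocompact action of $\Gamma$, a commuting action $t\mapsto T^t$ of $\Z^k$, and a Radon measure $\mu$ invariant under both.
\item A locally constant equivariant map $Y\to V$, written $y\mapsto y(0)$. We put $y(t)=(T^ty)(0)$, so that each $y$ defines a map $\Z^k\to V$.
\item For each box $I$, a $\Gamma$-stable $\sigma$-algebra $\cF_I$ of Borel sets, increasing in $I$. We require that $y(0)$ be $\cF_{\{0\}}$-measurable, and that $\psi\circ T^t$ be $\cF_{I+t}$-measurable whenever $\psi$ is $\cF_I$-measurable.
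\end{enumerate}
A \emph{test function} is a function $\varphi\in C_c(Y)$ which is $\cF_I$-measurable for some bounded $I$, and which satisfies $\int\varphi\psi\,d\mu=0$ for every bounded $\psi$ measurable for one of the coordinate halves.
\end{defn}

Fix a flow and a test function, and let $T_1,\dots,T_k$ be the generators of the $\Z^k$-action.

\begin{lem}\label{lem:average}
There is a constant $C$ such that, for every bounded $\Gamma$-invariant Borel function $\psi$ and all $i$ and $s\geq 1$,
\[
\Big|\frac1s\sum_{u=1}^s\int\varphi\cdot(\psi\circ T_i^u)\,d\mu\Big|\le C\|\psi\|_\infty\,s^{-1/2}.
\]
\end{lem}

\begin{proof}
Let $\bar\varphi=\sum_\gamma\varphi\circ\gamma$. This function is bounded and $\cF_I$-measurable. The quotient $\Gamma\backslash Y$ carries a finite $\Z^k$-invariant measure $\bar\mu$ such that $\int\varphi\psi\,d\mu=\int\bar\varphi\psi\,d\bar\mu$ for invariant $\psi$. When $|u|$ is large, $\bar\varphi\circ T_i^u$ is measurable for a coordinate half, so it is orthogonal to $\bar\varphi$ in $L^2(\bar\mu)$. Hence $\sum_{u=1}^s\bar\varphi\circ T_i^{-u}$ has $L^2$-norm $O(s^{1/2})$. Now apply the Cauchy--Schwarz inequality.
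\end{proof}

Call a tuple of integers \emph{one-sided} if its entries are all $\le0$ or all $\ge0$. Call a chain on $\Z$, depending on $s$, \emph{negligible} if it is a linear combination of one-sided tuples and of averages $\frac1s\sum_{u=1}^s(\kappa+u)$ of translates of a tuple $\kappa$, with the sum of the absolute values of the coefficients bounded independently of $s$. The tuples themselves may depend on $s$.

\begin{lem}\label{lem:negligible}
Let $f$ be a bounded invariant cochain on $V$. If $\kappa_1,\dots,\kappa_k$ have bounded norm and one of them is negligible, then
\[
\int\varphi(y)\,f\big(y(\kappa_1\times\dots\times\kappa_k)\big)\,d\mu(y)=O(s^{-1/2}).
\]
\end{lem}

\begin{proof}
Suppose $\kappa_i$ is negligible. By multilinearity we may assume that the other chains are tuples. If $\kappa_i$ is a one-sided tuple, then $f(y(\kappa_1\times\dots\times\kappa_k))$ is measurable for a coordinate half, and the integral is zero. If $\kappa_i$ is an average of translates, apply Lemma \ref{lem:average}.
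\end{proof}

\subsection{A criterion for independence}

For a bounded invariant $2k$-cocycle $c$ on $V$, put
\[
\rho_s=\frac1s\sum_{u=1}^s(u-s,0,u),\qquad
\langle c,\varphi\rangle_s=\int\varphi(y)\,c\big(y(\rho_s\times\dots\times\rho_s)\big)\,d\mu(y).
\]
The chain $\rho_s$ has norm one. Its boundary is the average of $(0,u)-(u-s,u)+(u-s,0)$, and is therefore negligible.

\begin{prop}\label{prop:criterion}
Let $c_1,c_2,\dots$ be bounded invariant $2k$-cocycles and let $\varphi_1,\varphi_2,\dots$ be test functions. Suppose that $\lim_{s\to\infty}\langle c_j,\varphi_n\rangle_s$ exists for $j\le n$, and that it is zero for $j<n$ and nonzero for $j=n$. Then the $c_j$ are linearly independent in $\overline H{}^{2k}_b(\Gamma,\R)$.
\end{prop}

\begin{proof}
We have $|\langle c,\varphi\rangle_s|\le C_\varphi\|c\|_\infty$ uniformly in $s$. If $c=\delta f$ with $f$ bounded and invariant, then $\langle c,\varphi\rangle_s\to0$ by the Leibniz rule and Lemma \ref{lem:negligible}. So the same holds when $c$ is a uniform limit of such coboundaries. Given a relation $\sum_{j\le n}\lambda_jc_j=0$ in reduced cohomology, pairing with $\varphi_n$ shows that $\lambda_n=0$.
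\end{proof}

It suffices to have a flow for a subgroup of finite index, since classes which are independent after restriction are independent.

\section{Construction and application of the cubical cocycles}\label{sec:cubes}

\subsection{Chains of halfspaces}

We use the combinatorial metric on the vertices of a cube complex. The complement of a halfspace $\h$ is $\h^*$, and its hyperplane is $\hat\h$. Two disjoint hyperplanes are \emph{strongly separated} if no hyperplane crosses both.

We need the following structure theory; see \cite[Propositions 2.6, 3.5 and 5.1, Theorem 7.2, and the Double Skewering Lemma]{CS}, and \cite[\S2]{NS} for the removal of the Euclidean factors. If $\Gamma$ and $k$ are as in Theorem \ref{thm:cubes}, then the quotient of $\Gamma$ by a virtually abelian normal subgroup is a cocompact lattice in $\Aut(X)$, where $X=X_1\times\dots\times X_k$ is a locally finite cocompact CAT(0) cube complex whose automorphisms permute the factors. Each $X_i$ has
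\begin{enumerate}
\item[(a)] three pairwise disjoint halfspaces;
\item[(b)] a pair of strongly separated hyperplanes;
\item[(c)] for any halfspaces $\kk\subset\h$, an automorphism $g$ with $g\h\subset\kk$.
\end{enumerate}
We replace $\Gamma$ by this quotient, and take $V$ to be the vertex set of $X$. In the rest of this subsection we work in one factor and omit the index $i$.

\begin{lem}\label{lem:schottky}
There are a halfspace $\h$ and automorphisms $\sigma_0,\sigma_1$ with the following properties. The halfspaces $\sigma_0\h,\sigma_1\h$ are disjoint and contained in $\h$. The halfspaces $\sigma_0^{-1}\h^*,\sigma_1^{-1}\h^*$ are disjoint and contained in $\h^*$. Each $\sigma_\epsilon\hat\h$ is strongly separated from $\hat\h$.
\end{lem}

\begin{proof}
By (b) and (c) there is a decreasing chain $\h_n=g^n\h$ whose hyperplanes are pairwise strongly separated. Any hyperplane crosses at most one of them, so it misses $\h_n$ and $\h_{-n}^*$ for large $n$. Then $\h_{-n}^*$ lies inside or outside each of the halfspaces in (a), and inside at most one. So two of these halfspaces lie in $\h_{-n}$, and a power of $g$ moves them to disjoint halfspaces $B_0,B_1\subset\h_1$. In the same way we find disjoint halfspaces $A_0,A_1\subset\h^*$. By (c) we may choose $\sigma_\epsilon$ with $\sigma_\epsilon A_\epsilon^*\subset B_\epsilon$. Then $\sigma_\epsilon\h\subset B_\epsilon$ and $\sigma_\epsilon^{-1}\h^*\subset A_\epsilon$.
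\end{proof}

Fix a vertex $o\in\h$ adjacent to $\hat\h$. For a sequence of letters $a\in\{0,1\}^\Z$, define
\[
g(0)=1,\qquad g(t+1)=g(t)\sigma_{a(t)},\qquad \h(t)=g(t)\h,\qquad x(t)=g(t)o.
\]
The $\h(t)$ form a decreasing strongly separated chain, and $x(t)\in\h(t)\setminus\h(t+1)$. As $t\to\pm\infty$, the vertex $x(t)$ eventually stays on one side of each hyperplane. It therefore converges to a point $\xi^\pm(a)$ of the Roller boundary, depending continuously on $a$. The point $\xi^+(a)$ is the only one lying in every $\h(t)$, and $\xi^-(a)$ is the only one lying in every $\h(t)^*$.

Changing a letter $a(t)$ with $t\ge0$ replaces $\h(t+1)$ by a disjoint halfspace, so it moves $\xi^+$ and fixes $\xi^-$. Changing a letter with $t<0$ replaces $\h(t)^*$ by a disjoint halfspace, so it moves $\xi^-$ and fixes $\xi^+$.

\begin{lem}\label{lem:near}
There is a constant $D$ such that, for all $a$ and $t$, every geodesic from $\h(t-1)^*$ to $\h(t+1)$ enters $\h(t)$ within distance $D$ of $x(t)$.
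\end{lem}

\begin{proof}
Let $v$ be the first vertex of the geodesic in $\h(t)$. A hyperplane separating $v$ from $x(t)$ crosses $\hat\h(t)$, so it misses $\h(t-1)^*$ and $\h(t+1)$. The vertex $v$ is on the same side of it as one endpoint of the geodesic, hence on the same side as $x(t-2)$ or $x(t+1)$. So $d(v,x(t))\le3\max_\epsilon d(o,\sigma_\epsilon o)$.
\end{proof}

\subsection{The cocycles}

For integers $\ell^-\le-2$ and $\ell^+\ge2$, put $\h^-=\h(\ell^-)^*$ and $\h^+=\h(\ell^+)$, and define $\eta$ by \eqref{eq:eta}. By strong separation, the nearest point projection onto $\h^\pm$ sends all of $\h^\mp$ to a single vertex $p^\pm$.

\begin{lem}\label{lem:median}
There is an $N$ such that, for every triple of vertices of $X_i$, the automorphisms $g$ for which $g\cdot\delta\eta$ is nonzero on the triple give at most $N$ different vertices $gp^+$.
\end{lem}

\begin{proof}
If $\delta\eta$ is nonzero on a triple, then the triple consists of $x\in\h^-$, $z\in\h^+$ and a vertex in neither. Its median $v$ also lies in neither. Put $L=d(\h^-,\h^+)$. We claim that $v$ is within distance $L$ of $\h^-$ or of $\h^+$.

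A hyperplane separating $v$ from $\h^+$ has $x$ on the side of $v$. So it either separates $\h^-$ from $\h^+$ or crosses $\hat\h^-$. If the claim fails, there is therefore a hyperplane $H$ which separates $v$ from $\h^+$ and crosses $\hat\h^-$. Likewise there is $H'$ which separates $v$ from $\h^-$ and crosses $\hat\h^+$. Choose $w\in\h^-$ on the opposite side of $H$ from $v$. Then $v,x,z,w$ lie in the four different quadrants of $H$ and $H'$, so these hyperplanes cross. But strong separation puts $H$ inside $\h(\ell^-+1)^*$ and $H'$ inside $\h(\ell^+-1)$, and these are disjoint. This proves the claim.

Now fix the triple and apply the claim to $g\h^\pm$. There are boundedly many halfspaces which omit $v$ and lie within distance $L$ of it. If $g\h^\pm$ is one of them, then $gp^\pm$ is the projection onto it of a vertex of the triple. Since $d(gp^-,gp^+)=L$, the lemma follows.
\end{proof}

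Make such a choice in each factor and pull the cochains $\eta_i$ back to $X$. On a given tuple, the nonzero terms of \eqref{eq:sum} have $\gamma(p_1^+,\dots,p_k^+)$ in a set of bounded cardinality. Vertex stabilizers are finite, so \eqref{eq:sum} is a bounded $\Gamma$-invariant cocycle.

\subsection{Evaluation on test functions}

Let $G=\prod_i\Aut(X_i)$ and $\Gamma_0=\Gamma\cap G$. Since $\Gamma_0$ is a cocompact lattice, $G$ is unimodular. Give $Y=G\times(\{0,1\}^\Z)^k$ the product of Haar measure and the uniform Bernoulli measure, and let $\Gamma_0$ act by left multiplication. Let $T_i$ multiply the first component on the right by $\sigma_{i,a_i(0)}$ and shift the sequence $a_i$. For $y=(g,a)$ put $y(0)=go$, where $o=(o_1,\dots,o_k)$. Then
\[
y(t)=g\cdot(x_1(t_1),\dots,x_k(t_k)).
\]
Let $\cF_I$ be generated by the $G$-components of $T^ty$ for $t\in I\cap\Z^k$, and by the letters $a_i(u)$ with $[u,u+1]\subset I_i$. This is a flow of rank $k$ for $\Gamma_0$.

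\begin{proof}[Proof of Theorem \ref{thm:cubes}]
\emph{Choice of sequences.} For $\gamma\in\Gamma$ and a permutation $\pi$ of the $2k$ labels $(i,\pm)$, let $Z_{\gamma,\pi}$ be the set of $a$ for which $\gamma$ permutes the points $\xi_i^\pm(a)$ according to $\pi$. This set is closed. It has empty interior if $\pi\ne1$, since changing a distant letter moves just one of these points. By Baire's theorem we may fix $a^0$ outside the boundaries of all these sets. Thus:
\begin{equation}\label{eq:generic}
\text{if $\gamma$ permutes the $\xi_i^\pm(a^0)$, then it fixes every $\xi_i^\pm(a)$ for all $a$ near $a^0$.}
\end{equation}
From now on $\h_i(t)$ and $x_i(t)$ refer to $a^0$. For large $R$, choose $\ell_i^-<0<\ell_i^+$ with $d(o_i,x_i(\ell_i^\pm))=R+O(1)$. Here and below, $O(1)$ is independent of $R$. Let $c_R$ be the resulting cocycle \eqref{eq:sum}.

\emph{The test function.} Call $a_i(\ell_i^-)$ and $a_i(\ell_i^+-1)$ the \emph{outer} letters, and those strictly between them the \emph{inner} letters. Let $U$ be a compact open subgroup of $G$ which preserves $\h_i(t)$ for $\ell_i^-\le t\le\ell_i^+$; we will shrink it once more below. Put $\varphi_R(g,a)=0$ unless $g\in U$ and all inner letters agree with those of $a^0$. In that case put $\varphi_R(g,a)=(-1)^e$, where $e$ is the number of outer letters which differ from those of $a^0$.

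Changing $a_i(\ell_i^+-1)$ preserves $\mu$, negates $\varphi_R$, and fixes every function measurable for $\{t_i\le0\}$. Changing $a_i(\ell_i^-)$ does the same for $\{t_i\ge0\}$. So $\varphi_R$ is a test function.

\emph{The pairing.} Let $R'\le R$. Write $\eta_{\gamma,i}$ for the factor on $X_i$ in the $\gamma$-term of $c_{R'}$, and $y_i$ for the $i$th component of $y$. Expand each term by \eqref{eq:ez}. The products involving a face $(0,u)$ or $(u-s,0)$ integrate to zero against $\varphi_R$. Therefore
\begin{equation}\label{eq:pairing}
\langle c_{R'},\varphi_R\rangle_s=\frac{(-1)^k}{s^k}\sum_{1\le u_1,\dots,u_k\le s}\ \sum_{\gamma\in\Gamma}\int\varphi_R\prod_i\eta_{\gamma,i}\big(y_i(u_i-s),y_i(u_i)\big)\,d\mu.
\end{equation}
In each integral, sum first over the outer letters. This replaces the $i$th factor by
\[
\eta_{\gamma,i}(\alpha,\beta)-\eta_{\gamma,i}(\alpha',\beta)-\eta_{\gamma,i}(\alpha,\beta')+\eta_{\gamma,i}(\alpha',\beta'),
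\]
where $\alpha,\alpha'$ are either equal or both in $\h_i(\ell_i^-+1)^*$, and $\beta,\beta'$ are either equal or both in $\h_i(\ell_i^+-1)$. If this is nonzero, then one of the two hyperplanes of $\eta_{\gamma,i}$ separates $\alpha$ from $\alpha'$, and the other separates $\beta$ from $\beta'$. By strong separation they lie inside $\h_i(\ell_i^-+2)^*$ and $\h_i(\ell_i^+-2)$. The two halfspaces of $\eta_{\gamma,i}$ are disjoint, so $\gamma$ can contribute only if, for every $i$,
\begin{equation}\label{eq:span}
\text{one halfspace of $\eta_{\gamma,i}$ lies in $\h_i(\ell_i^-+2)^*$ and the other in $\h_i(\ell_i^+-2)$.}
\end{equation}
This is impossible if $R$ is large compared with $R'$, and then $\langle c_{R'},\varphi_R\rangle_s=0$.

Now let $R'=R$, suppose that $\gamma$ satisfies \eqref{eq:span}, and let $\gamma X_j=X_i$. Join $\gamma x_j(\ell_j^--1)$ to $\gamma x_j(\ell_j^+)$ by a geodesic. By Lemma \ref{lem:near} it passes within $D$ of $\gamma o_j$, at distance $R+O(1)$ from both endpoints. By the same lemma and \eqref{eq:span}, it passes within $D$ of $x_i(\ell_i^-+3)$, $o_i$ and $x_i(\ell_i^+-3)$, in this order or the reverse. So it passes $o_i$ at distance at least $R-O(1)$ from both endpoints, and $d(o_i,\gamma o_j)=O(1)$. Hence $\gamma$ lies in a finite set $S$ independent of $R$.

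If an element of $S$ satisfies \eqref{eq:span} for arbitrarily large $R$, then it permutes the points $\xi_i^\pm(a^0)$. Let $S_0\ni1$ be the set of elements of $S$ which permute these points. For $R$ large, only $S_0$ contributes to \eqref{eq:pairing}. By \eqref{eq:generic}, for $R$ large its elements fix every $\xi_i^\pm(a)$ whenever $\varphi_R(g,a)\ne0$. Fix such an $R$, and shrink $U$ so that it preserves the halfspaces of $\eta_{\gamma,i}$ for all $\gamma\in S_0$.

As $s\to\infty$, both $u_i$ and $s-u_i$ are large for all but a vanishing proportion of the terms. Dominated convergence gives
\[
\lim_{s\to\infty}\langle c_R,\varphi_R\rangle_s=(-1)^k|S_0|\int\varphi_R(g,a)\prod_i\eta_i\big(\xi_i^-(a),\xi_i^+(a)\big)\,d\mu.
\]
On the support of $\varphi_R$, the product is $1$ if all outer letters agree with those of $a^0$, and is $0$ otherwise. So the limit is nonzero. Proposition \ref{prop:criterion} now applies to a rapidly increasing sequence of values of $R$.
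\end{proof}

\section{The Steinberg cocycles and applications}\label{sec:buildings}

Let $X$ and $\Gamma$ be as in Theorem \ref{thm:buildings}, and let $V$ be the vertex set of $X$. We use the complete apartment system, and refer to \cite{AB} for standard facts. The triangles of $X$ are called \emph{alcoves}. The building at infinity $\Delta$ is a generalized $m$-gon with $m\in\{3,4,6\}$. We regard it as a graph, so that its Steinberg module is the space $Z_1(\Delta)$ of finitely supported real $1$-cycles.

\subsection{A bilinear form on the Steinberg module}

Let $E$ be an apartment and $a\subset E$ an alcove. Taking the initial directions of rays from an interior point of $a$ gives a simplicial map $\pi_a$ from $\Delta$ to the $2m$-cycle $\partial E$. For a vertex $\xi$ of $\Delta$, the Busemann function $\beta_\xi$ is affine on $a$, with gradient opposite to $\pi_a(\xi)$.

Suppose that $a,a'\subset E$ are adjacent across a wall $H$. The retraction centred at an edge $C$ of $\Delta$ is either an isometry or a fold on $a\cup a'$. So, on $C$, the map $\pi_{a'}$ is either $\pi_a$ or $\pi_a$ followed by reflection in $H$. If $\pi_a(\xi)\ne\pi_{a'}(\xi)$ for some such pair, we call $H$ a \emph{break wall} of $\xi$ in $E$. The convex function $\beta_\xi|_E$ is the maximum of at most $2m$ affine functions, so $\xi$ has at most $\binom{2m}2$ break walls in $E$.

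Let $P\subset E$ be a bounded convex union of alcoves. Call $\xi$ \emph{stable} if $\pi_a(\xi)$ is the same for all $a\subset P$. Define a linear map $\pi_P\colon C_1(\Delta)\to C_1(\partial E)$ by sending an edge with both vertices stable to its image under $\pi_a$, and every other edge to zero. Orient the edges of $\partial E$ cyclically, label them by $\Z/2m$, and write $\pi_P(A)_j$ for the coefficients of $\pi_P(A)$. Put
\[
F_P(A,A')=\sum_{j\in\Z/2m}w_j\,\pi_P(A)_j\,\pi_P(A')_{j+m},
\]
where $w_0=w_m=1$, $w_1=w_{m+1}=-1$, and the other $w_j$ are zero. Any $m$ consecutive weights sum to zero. The form depends only on $P$ and the labelling of its directions, and not on $E$. Define $F_{\gamma P}$ by transport of structure.

Suppose that $F_P(C,C')\ne0$ for two edges. From an interior point of any alcove of $P$, the rays to the midpoints of $C$ and $C'$ then form a geodesic line. So $C$ and $C'$ are opposite, and $P$ lies in the apartment $E(C,C')$ which they span. Conversely, if $P\subset E(C,C')$ and $C$ has direction $j$, then $F_P(C,C')=\pm w_j$.

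\begin{lem}\label{lem:form}
For every $n$ there is an $N$ such that, if $A,A'\in Z_1(\Delta)$ are each supported on at most $n$ edges, then $F_{\gamma P}(A,A')\ne0$ for at most $N$ elements $\gamma\in\Gamma$.
\end{lem}

\begin{proof}
For a nonzero term, $\gamma P$ lies in one of at most $n^2$ apartments $E(C,C')$. Fix one of them, $E'$, and consider the break walls in $E'$ of the vertices of $A$ and $A'$. Their number is bounded in terms of $n$.

Since $A$ is a cycle, $\partial\pi_{\gamma P}(A)$ is supported on the directions of stable vertices $\xi$ which are joined in $A$ to unstable vertices $\xi'$. For such a pair, the direction of $\xi'$ changes across some break wall $H$ passing through $\gamma P$. The edge $\xi\xi'$ is then reflected in $H$ while the direction of $\xi$ is unchanged. So that direction is an endpoint of $H$. The same applies to $A'$.

Suppose that all break walls meeting $\gamma P$ are parallel. Then both boundaries are supported on one pair of opposite vertices of $\partial E'$. Hence $\pi_{\gamma P}(A)$ and $\pi_{\gamma P}(A')$ have constant coefficients on each of the two arcs between these vertices. The weights sum to zero on each arc, so $F_{\gamma P}(A,A')=0$.

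For a nonzero term, therefore, $\gamma P$ meets two non-parallel break walls. These make an angle of at least $\pi/m$, so $\gamma P$ lies within bounded distance of their intersection. There are boundedly many such intersections, and the action is geometric.
\end{proof}

We thus obtain a $\Gamma$-invariant bilinear form $B_P=\sum_{\gamma\in\Gamma}F_{\gamma P}$ on $Z_1(\Delta)$.

\subsection{The cocycles}

Fix an edge of $\Delta$ and one of its vertices $\nu$. Every vertex $\xi$ has a unique shortest path to this edge. This gives a path from $\nu$ to $\xi$ of length at most $m$, which is a Borel function of $\xi$ for the cone topology. Average these data over the stabilizer of one vertex in each $\Gamma$-orbit of $V$, and extend equivariantly. For $x\in V$ we obtain chains $\nu_x\in C_0(\Delta)$ and $h_x(\xi)\in C_1(\Delta)$ with
\[
\partial h_x(\xi)=\xi-\nu_x.
\]
Their norms and the cardinalities of their supports are uniformly bounded. Extend $h_x$ linearly. For $x,x'\in V$ and adjacent vertices $\xi,\xi'$ of $\Delta$, put
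\[
p(x,x')=h_x(\nu_{x'}),\qquad p(x,\xi)=-p(\xi,x)=h_x(\xi),\qquad p(\xi,\xi')=[\xi,\xi'].
\]
With $\nu_\xi=\xi$, we have $\partial p(v,v')=\nu_{v'}-\nu_v$ in every case. So $\theta=\delta p$ takes values in $Z_1(\Delta)$ wherever it is defined. Put
\begin{equation}\label{eq:cP}
c_P(v_0,\dots,v_4)=B_P\big(\theta(v_0,v_1,v_2),\theta(v_2,v_3,v_4)\big).
\end{equation}
This is $\Gamma$-invariant, and it is bounded by Lemma \ref{lem:form}. On $V$ it is a cup product of cocycles, and hence a cocycle.

\subsection{The flow}

Let $\Sigma$ be the model apartment, with a special vertex as origin. Let $Y$ be the space of type-preserving isometries $y$ from $\Sigma$ onto apartments of $X$. The type-preserving subgroup $\Gamma_0\subset\Gamma$ has finite index, and acts properly and cocompactly on $Y$.

Each panel of $X$ lies in $q+1$ alcoves, where $q\ge2$ depends only on its type. Let $K\subset\Sigma$ be a bounded convex union of alcoves, and let $b$ be an alcove outside $K$ adjacent to an alcove $a$ of $K$. Every alcove of $K$ projects to $a$ on the common panel. So an embedding of $K$ extends to $K\cup b$, preserving Weyl distances, in exactly $q$ ways. Each of these extends uniquely to the combinatorial convex hull of $K\cup b$. By induction, the number of extensions from $K$ to any larger such set is independent of the embedding.

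There is therefore a measure $\mu$ on $Y$ which gives the same mass to all embeddings of each $K$, and mass one to each embedding of a fixed alcove. The normalization then holds at adjacent alcoves too, and so at all alcoves. Thus $\mu$ is invariant under $\Gamma_0$ and under the affine Weyl group. It has the following property.
\begin{itemize}
\item[$(*)$] Let $K$ be a closed half-plane bounded by a wall, and let $b$ be an alcove outside $K$ with a panel on that wall. Conditionally on $y|_K$, the alcove $y(b)$ is uniformly distributed among its $q$ possible values.
\end{itemize}

Choose translations $e_1,e_2$ in the affine Weyl group along the two sides of a sector at the origin, and use them as a basis of $\Sigma$. Let $\Z^2$ act on $Y$ by precomposition, and let $\cF_I$ be generated by $y|_I$. This is a flow of rank two. Write $\xi_i^\pm(y)$ for the endpoint of the ray $y(\pm\R_{\ge0}e_i)$, and $C^\pm(y)=[\xi_1^\pm,\xi_2^\pm]$ for the resulting opposite edges of $\Delta$.

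\begin{prop}\label{prop:limit}
For every test function $\varphi$,
\[
\lim_{s\to\infty}\langle c_P,\varphi\rangle_s=\pm\sum_{\gamma\in\Gamma}\int\varphi(y)\,F_{\gamma P}\big(C^-(y),C^+(y)\big)\,d\mu(y).
\]
\end{prop}

\begin{proof}
Enlarge the chain complex of $\Z$ by allowing $-\infty$ as the first entry of a tuple and $\infty$ as the last, with tuples having no finite entry set equal to zero. Up to signs, this is the tensor product of the original complex with two copies of the complex $\R\xrightarrow{1}\R$. Define $y(\kappa_1\times\kappa_2)$ by applying $y$ to the shuffle product of the finite parts, prefixing $\xi_i^-(y)$ if $\kappa_i$ begins with $-\infty$, and appending $\xi_i^+(y)$ if it ends with $\infty$. Ideal vertices on each side are put in the order of $i$. With the Koszul signs, the Leibniz rule holds modulo tuples with no finite entry, and these have degree at most three.

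Only the first two entries of such a tuple can be of the form $\xi_i^-$, and only the last two of the form $\xi_i^+$. So \eqref{eq:cP} is defined on all the resulting $4$-simplices. It is still a cocycle, since the identity $\delta c_P=0$ on a $5$-simplex uses $\delta\theta=0$ only on the first four and the last four entries. Consequently
\[
\Lambda(\kappa_1,\kappa_2)=\int\varphi(y)\,c_P\big(y(\kappa_1\times\kappa_2)\big)\,d\mu(y)
\]
satisfies $\Lambda(\partial\kappa_1,\kappa_2)=\pm\Lambda(\kappa_1,\partial\kappa_2)$. The proof of Lemma \ref{lem:negligible} applies to $\Lambda$ unchanged, because translations fix the ideal vertices and each coordinate half determines the three ideal vertices in its closure.

Put $\varepsilon=(-\infty,0,\infty)$. Its boundary is a sum of one-sided tuples. We have
\begin{align*}
\partial\big[(-\infty,0,u,\infty)-(-\infty,u-s,0,u)\big]
&=\varepsilon-(u-s,0,u)\\
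&\quad+(0,u,\infty)+(-\infty,u-s,0)\\
&\quad-(-\infty,u,\infty)-(-\infty,u-s,u).
\end{align*}
Average over $1\le u\le s$. The last two lines become negligible. So $\varepsilon-\rho_s$ is the boundary of a chain of norm at most two, plus a negligible chain. Since $\partial\varepsilon$ and $\partial\rho_s$ are negligible, we may replace one argument at a time to get
\[
\Lambda(\rho_s,\rho_s)=\Lambda(\varepsilon,\rho_s)+O(s^{-1/2})=\Lambda(\varepsilon,\varepsilon)+O(s^{-1/2}).
\]

Finally, with $x=y(0)$, we have $y(\varepsilon\times\varepsilon)=\pm(\xi_1^-,\xi_2^-,x,\xi_1^+,\xi_2^+)$. The value of $c_P$ on this tuple is
\[
\sum_\gamma F_{\gamma P}\big(C^-+h_x(\xi_1^-)-h_x(\xi_2^-),\ C^++h_x(\xi_1^+)-h_x(\xi_2^+)\big).
\]
The sum of the absolute values is bounded by Lemma \ref{lem:form}, so we may integrate term by term. Now expand a single term bilinearly. Every summand other than $F_{\gamma P}(C^-,C^+)$ depends on $x$ and at most three of the ideal vertices. It is therefore measurable for a coordinate half, and integrates to zero against $\varphi$.
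\end{proof}

\subsection{Evaluation on test functions}

We first choose an apartment without symmetries.

\begin{lem}\label{lem:apartment}
There is $y_0\in Y$ such that every $\gamma\in\Gamma$ which preserves $E_0=y_0(\Sigma)$ fixes it pointwise.
\end{lem}

\begin{proof}
By Baire's theorem, it suffices to show that the closed set $\{y:\gamma y=yw\}$ has empty interior for each $\gamma\in\Gamma$ and each simplicial automorphism $w\ne1$ of $\Sigma$. Let $K\subset\Sigma$ be bounded and convex. We claim that, for some alcove $b$, a wall missing $K$ separates $b$ from $wb$. Only finitely many walls meet $K$. If $w$ is not a translation, take $b$ with large displacement. If it is a translation, take $b$ far from all of these walls.

By thickness, we can alter $y$ beyond the separating wall so as to change exactly one of $y(b)$ and $y(wb)$, while keeping $y|_K$. This destroys the equation $\gamma y=yw$.
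\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:buildings}]
Let $o=y_0(0)$. For large $R$, let $Q_R\subset\Sigma$ be a parallelogram around the origin bounded by four walls parallel to $e_1$ or $e_2$, each at distance $R+O(1)$ from the origin. Write $Q_R=K_1\cap\dots\cap K_4$ as an intersection of closed half-planes. Let $b_j$ be an alcove outside $K_j$ with a panel on $\partial K_j$ containing the foot of the perpendicular from the origin. For $R$ large, $b_j$ lies in the other three half-planes. Let $q_j$ be the parameter of that panel, and put
\[
\varphi_R(y)=\one\big[y|_{Q_R}=y_0|_{Q_R}\big]\prod_{j=1}^4\Big(\one\big[y(b_j)=y_0(b_j)\big]-\frac1{q_j}\Big).
\]
By $(*)$, the function $\varphi_R$ is orthogonal to every bounded function of $y|_{K_j}$, for each $j$. Each coordinate half lies in some $K_j$, so $\varphi_R$ is a test function.

Let $D_R\subset\Sigma$ be the combinatorial convex hull of the four $b_j$ and the disc of radius $R$ about the origin. In the direction normal to any wall, $D_R$ extends at most $R+O(1)$ from the origin. Put $P_R=y_0(D_R)$, and label its directions so that $C^-(y_0)$ has label $0$.

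Let $R'\le R$. The function $F_{\gamma P_{R'}}(C^-(y),C^+(y))$ vanishes unless $\gamma P_{R'}\subset y(\Sigma)$. In that case its value is determined by the set $D'=y^{-1}(\gamma P_{R'})$ and the isometry $\iota=y|_{D'}$. It is thus a combination of the indicator functions of the countably many disjoint events $\{y|_{D'}=\iota\}$. Such an event can contribute to Proposition \ref{prop:limit} for $\varphi_R$ only if it meets the support of $\varphi_R$ and $D'$ is contained in none of the $K_j$. This is impossible if $R$ is large compared with $R'$, and then $\langle c_{P_{R'}},\varphi_R\rangle_s\to0$.

Now let $R'=R$, consider a contributing event, and put $o'=\iota^{-1}(\gamma o)$. The set $D'$ reaches beyond all four walls $\partial K_j$, but extends at most $R+O(1)$ from $o'$ in their normal directions. So $o'$ is within distance $O(1)$ of the origin. Since $y=y_0$ on $Q_R$, we have $\gamma o=y_0(o')$ for $R$ large, and $\gamma$ lies in a finite set $S$ independent of $R$.

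By Lemma \ref{lem:apartment}, there is $R_0$ with the following property: an element of $S$ which maps the disc of radius $R_0$ about $o$ in $E_0$ into $E_0$ fixes $E_0$ pointwise. Our element $\gamma$ maps this disc to the image under $\iota$ of the disc of radius $R_0$ about $o'$. For $R$ large the latter lies in $Q_R$, where $\iota$ agrees with $y_0$. So $\gamma$ fixes $E_0$ pointwise. It follows that $D'=D_R$ and $\iota=y_0|_{D_R}$, and that $F_{\gamma P_R}=F_{P_R}$.

Let $n_0\ge1$ be the order of the pointwise stabilizer of $E_0$. Proposition \ref{prop:limit} now gives
\[
\lim_{s\to\infty}\langle c_{P_R},\varphi_R\rangle_s
=\pm n_0\cdot\mu\{y:y=y_0\text{ on }Q_R\cup D_R\}\cdot\prod_{j=1}^4\Big(1-\frac1{q_j}\Big)\ne0.
\]
We conclude by Proposition \ref{prop:criterion}, as before.
\end{proof}

\subsection{Two-dimensional complexes}

\begin{proof}[Proof of Corollary \ref{cor:two}]
By the rank rigidity theorem of Ballmann and Brin \cite{BB}, either $\Gamma$ contains a rank one isometry, or the complex is isometric to a thick irreducible Euclidean building or to a product of two trees. In the first case $\Gamma$ is virtually cyclic or $H^2_b(\Gamma,\R)$ is infinite-dimensional \cite{BF}. The second case is Theorem \ref{thm:buildings}.

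Consider a product of two trees. If neither is a line, then $\Gamma$ preserves the square complex defined by their branch points, and Theorem \ref{thm:cubes} applies. If both are lines, then $\Gamma$ is virtually abelian. There remains $T\times\R$, where $T$ is not a line. Choose an element $z$ of infinite order in the stabilizer of a branch point of $T$. This stabilizer is virtually cyclic and commensurated. Comparing translation lengths shows that each generator of $\Gamma$ conjugates some power $z^n$ to $z^{\pm n}$. Hence a power of $z$ generates a normal subgroup. Its fixed set in $T$ is a nonempty invariant subtree, and so is all of $T$. The quotient acts geometrically on $T$, and Theorem \ref{thm:cubes} applies to it with $k=1$.
\end{proof}

\end{document}
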